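\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\DD}{\mathcal D}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\word}{\operatorname{word}}

\begin{document}

\title[Sorting networks of arbitrary length]
{Random sorting networks of arbitrary length and geodesics in the lower tail}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the limiting position of a comparator in a uniformly random
primitive sorting network of any prescribed length. This extends the semicircle
law of [Angel--Holroyd--Romik--Vir\'ag '07] from reduced words to all Hecke words
for the longest permutation. The comparators that cannot be deleted follow an
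explicit deformation of the semicircle law, and their proportion drops to zero
at four times the minimal length. The same deformation is the limit law of the
endpoint of the point-to-line geodesic in exponential last passage percolation,
conditioned on a lower tail large deviation. For this model it makes exact the
delocalization phenomenon of [Basu--Ganguly--Sly '19]. We also obtain the
endpoint law throughout the range of moderate deviations. The proofs use Hecke
insertion and a Lax pair for a Wronskian of Bessel functions.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Random sorting networks}

Each word $a=a_1\cdots a_M$ in the alphabet $\{1,\dots,n-1\}$ describes a network
of comparators on $n$ wires: the letter $k$ puts the numbers on wires $k$ and
$k+1$ in increasing order. The word is a {\em (primitive) sorting network\/} if
it sorts every input \cite[\S5.3.4]{Knuth}. This happens exactly when $a$ has a
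subword which is a reduced word for the longest permutation $w_0\in S_n$. In
particular $M\ge N:=\binom n2$. We call a comparator {\em essential\/} if the
network no longer sorts after its deletion, and {\em redundant\/} otherwise.

Two ends of the range of $M$ have been studied. For $M=N$, Angel, Holroyd, Romik,
and Vir\'ag proved that the scaled position $2a_j/n-1$ of a comparator in a
uniformly random network converges to the semicircle law \cite{AHRV}, and
Dauvergne later found the limit of the entire network \cite{Dau}. The proof of
the semicircle law rests on the Edelman--Greene bijection \cite{EG} and the hook
length formula, both of which require the word to be reduced. At the other end,
the work of Angel, Holroyd, and Romik on the oriented swap process \cite{AHR}
implies that almost every word of length $(4+\eps)N$ sorts, so that the
positions are asymptotically uniform. Our first theorem gives the limit law for
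all lengths.

For $0\le\gamma<1$, let $\sigma_\gamma$ be the probability measure with density
\begin{equation}\label{E:sigma}
 \frac{2}{\pi(1-\gamma)^2}
 \left(\sqrt{1-\gamma^2-x^2}-\gamma\arccos\frac{\gamma}{\sqrt{1-x^2}}\right),
 \qquad |x|<\sqrt{1-\gamma^2}.
\end{equation}
Thus $\sigma_0$ is the semicircle law.

\begin{thm}\label{T:network}
Let $a$ be a uniformly random sorting network of length $M$ on $n$ wires, and let
$j=j(n)\in\{1,\dots,M\}$. Suppose that $M/N\to\kappa\in[1,\infty]$ as
$n\to\infty$, and set $\gamma=\min(\sqrt\kappa-1,\,1)$.
\begin{enumerate}
\item[(a)] The probability that the $j$th comparator is essential tends to
 $\bigl(\frac{1-\gamma}{1+\gamma}\bigr)^2$.
\item[(b)] If $\kappa<4$, then conditionally on this comparator being essential,
 the law of $2a_j/n-1$ converges to $\sigma_\gamma$.
\item[(c)] If $M>N$, then conditionally on this comparator being redundant, $a_j$
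 is uniformly distributed on $\{1,\dots,n-1\}$.
\end{enumerate}
\end{thm}

\begin{example}
Let $M\sim\frac94N$, so that $\gamma=\frac12$. A comparator is essential with
limiting probability $\frac19$. The limit law of its scaled position is
$\frac19\sigma_{1/2}+\frac89\,\mathrm{Unif}[-1,1]$. This law has constant
density outside the interval $|x|<\sqrt3/2$.
\end{example}

Theorem~\ref{T:network} concerns the law of one comparator. We do not determine
the joint law of several comparators or the trajectories of the sorted numbers.

\subsection{Geodesics in the lower tail}

Let $\delta=(n-1,n-2,\dots,1)$ be the staircase partition, drawn in English
notation, and let $c_k$ be its corner in column $k$. Give the boxes independent
exponential weights of mean one. Let $L_k$ be the largest total weight of a path
from the upper-left box to $c_k$ which moves down or right at each step. The
{\em point-to-line last passage time\/} is $L=\max_kL_k$. The maximizing path is
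the {\em geodesic}, and we let $K$ be the column in which it ends.

Typically $L$ is within order $n^{1/3}$ of $2n$, and $K$ is within order
$n^{2/3}$ of $n/2$. The endpoint distribution on this scale was computed by
Moreno Flores, Quastel, and Remenik \cite{MQR} and by Schehr \cite{Schehr}.
Deuschel and Zeitouni \cite{DZ} raised the question of how a geodesic behaves
when its weight is conditioned to be too small by a constant factor. Basu,
Ganguly, and Sly \cite{BGS} proved for a large class of point-to-point models
that the geodesic then does not concentrate near any deterministic curve. Limit
laws for geodesics are known in the upper tail \cite{Liu,GHZ}, but we know of
none in the lower tail. The next theorem gives the law of $K$ in the whole lower
tail.

\begin{thm}\label{T:lpp}
Let $t=t(n)$ be positive and bounded away from zero, and suppose that
$(2n-t)/n^{1/3}\to\infty$. Condition either on $L\le t$ or on $L=t$.
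\begin{enumerate}
\item[(a)] If $t/2n\to\gamma\in[0,1)$, then the law of $2K/n-1$ converges to
 $\sigma_\gamma$.
\item[(b)] If $t/2n\to1$, then the law of $(2K-n)/\sqrt{n(2n-t)}$ converges to
 the measure with density $\frac{8}{3\pi}(1-x^2)^{3/2}$ on $[-1,1]$.
\end{enumerate}
\end{thm}

Conditioning on $L=t$ is defined by the continuous joint density
\eqref{E:density} below.

\subsection{Wronskians}

The Hecke insertion of Buch, Kresch, Shimozono, Tamvakis, and Yong \cite{BKSTY}
converts sorting networks into standard set-valued tableaux of shape $\delta$.
The generating function for these tableaux and the distribution function of $L$
are the same Wronskian, up to exponential factors. As a result, both theorems
reduce to the asymptotics of the ratios obtained by removing one corner from
$\delta$.

In place of the hook length formula we use the wave function attached to this
Wronskian. Its construction goes back to Darboux and Crum \cite{Crum}, and its
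two differential equations form a Lax pair of the kind familiar from
isomonodromic deformations \cite{JM}. A formula for an endpoint density in terms
of products of solutions of a Lax pair appears in \cite{Schehr}, in the Airy
scaling. Here we write the moments of the endpoint as residues of rational
functions. Each function has one unwanted pole, and a convexity argument shows
that its contribution is exponentially small.

\subsection{Outline of the paper}

Section~\ref{S:exact} contains the exact formulas for sorting networks and last
passage times. In Section~\ref{S:wave} we study the wave function and prove
Theorem~\ref{T:lpp}. In Section~\ref{S:fixed} we pass from generating functions
to networks of a fixed length and prove Theorem~\ref{T:network}. Throughout we
write $m=n-1$.

\section{Hecke words and last passage times}\label{S:exact}

\subsection{Hecke insertion}

The {\em $0$-Hecke monoid\/} consists of words modulo the relations
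$pp\equiv p$, $pqp\equiv qpq$, and $pq\equiv qp$ for $|p-q|\ge2$. A word in
$\{1,\dots,m\}$ is a sorting network if and only if it is a {\em Hecke word\/}
for $w_0$, that is, equivalent to a reduced word for $w_0$
\cite[Lemma~3.4]{KM}.

\begin{lemma}\label{L:rotate}
In a uniformly random sorting network of length $M$, the joint law of $a_j$ and
the event that the $j$th comparator is essential does not depend on $j$.
\end{lemma}
\begin{proof}
We use the rotation $a_1a_2\cdots a_M\mapsto a_2\cdots a_M\,(n-a_1)$, as in
\cite{AHRV,CLS}. It is a bijection on words of each length, and it permutes the
reduced words for $w_0$ because $w_0s_kw_0=s_{n-k}$. It therefore shifts
cyclically the sets of positions that carry a reduced word for $w_0$. A
comparator is essential exactly when it lies in all of these sets.
\end{proof}

An {\em increasing tableau\/} has positive integer entries that increase
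strictly along rows and columns. We need the following facts about Hecke
insertion \cite[\S3, Theorem~4 and Lemma~1]{BKSTY}. Insertion is a bijection
$(Y,x)\mapsto(T,c,\alpha)$. Here $Y$ and $T$ are increasing tableaux, $x$ is a
positive integer, $c$ is a corner of $T$, and $\alpha\in\{0,1\}$. If $T$ has
shape $\la$, then $Y$ has shape $\la$ when $\alpha=0$ and shape $\la-c$ when
$\alpha=1$. The column reading words satisfy $\word(T)\equiv x\,\word(Y)$. To
recover $x$, one starts with the entry of $c$ and visits the columns to the left
of $c$ from right to left, each time passing to the largest entry of the column
that is smaller than the current value.

By induction on $M$, the number of words of length $M$ whose successive
insertion produces $T$ depends only on the shape $\la$ of $T$. This number
$f^{\la,M}$, which also counts standard set-valued tableaux, satisfies
\begin{equation}\label{E:frec}
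 f^{\la,M}=\sum_{c}\bigl(f^{\la,M-1}+f^{\la-c,M-1}\bigr),
\end{equation}
where the sum is over the corners of $\la$.

\begin{lemma}\label{L:count}
There are $f^{\delta,M}$ sorting networks of length $M$. Among them,
$f^{\delta,M-1}$ end with a redundant letter $k$, and $f^{\delta-c_k,M-1}$ end
with an essential letter $k$.
\end{lemma}
\begin{proof}
Reversal preserves sorting networks, so a word is a sorting network exactly when
the word of its insertion tableau $T$ is one. Such a tableau has at least $N$
boxes, and its entries satisfy $i+j-1\le T(i,j)\le m$. Hence $T$ has shape
$\delta$ and $T(i,j)=i+j-1$. This gives the first count, and the second follows
by deleting the last letter.

Starting from the corner $c_k$ of $T$, the value $m$ drops by one in each of
$k-1$ columns, so the recovered letter is $n-k$. Thus
$f^{\delta,M-1}+f^{\delta-c_k,M-1}$ networks end with $n-k$. Replacing every
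letter $p$ by $n-p$ shows that equally many end with $k$.
\end{proof}

\subsection{Generating functions}

For any partition $\la$, let $L(\la)$ be the largest weight of a down-right path
inside $\la$, and set $G_\la(t)=\PP(L(\la)\le t)$. Let
$\mathcal C_\la\subset\mathbb R_{\ge0}^\la$ be the polytope of weights for which
$L(\la)\le1$. Let $\mu_\la$ be the image of Lebesgue measure on $\mathcal C_\la$
under the sum of the coordinates. Then
\begin{equation}\label{E:Gint}
 G_\la(t)=t^{|\la|}\int e^{-tS}\,d\mu_\la(S),
\end{equation}
which extends $G_\la$ to an entire function. The event $L(\la)\le t$ is convex
jointly in $t$ and the weights. By Pr\'ekopa's theorem on marginals of
log-concave functions, $G_\la$ is log-concave on $(0,\infty)$.

Let $c$ be a corner of $\la$. The exponential density is equal to its tail
function. By conditioning on all weights except that of $c$, we get
\begin{equation}\label{E:density}
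 \PP\bigl(L(\la)\in dt,\text{ geodesic ends at }c\bigr)
 =\bigl(G_{\la-c}(t)-G_\la(t)\bigr)\,dt .
\end{equation}
Consequently
\begin{equation}\label{E:Gode}
 G_\la'=\sum_c\,(G_{\la-c}-G_\la).
\end{equation}
These equations determine all $G_\la$, given that $G_\varnothing=1$ and
$G_\la(0)=0$ for $\la\ne\varnothing$. Comparing \eqref{E:Gode} with
\eqref{E:frec} shows that $\sum_Mf^{\la,M}t^M/M!=(-1)^{|\la|}G_\la(-t)$.
Therefore
\begin{equation}\label{E:fint}
 f^{\la,M}=\frac{M!}{(M-|\la|)!}\int S^{M-|\la|}\,d\mu_\la(S)
 \qquad(M\ge|\la|).
\end{equation}

We write $\oint$ for $\frac1{2\pi i}$ times the integral over a large circle
about the origin. Set $y=u^2-\frac14$ and
\[
 F_k(t)=\oint e^{tu}y^{-k}\,du,\qquad
 W=\det\bigl(F_k^{(j)}\bigr)_{1\le k\le m,\ 0\le j<m}.
\]
The $F_k$ are odd entire functions; up to a power of $t$ and a constant, they
are modified Bessel functions of half-integer order. Let $W_k$ be the
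determinant obtained from $W$ by differentiating row $k$.

\begin{lemma}\label{L:wronskian}
We have $G_\delta=e^{-mt/2}\,W$ and $G_{\delta-c_k}=e^{-mt/2}(W_k+\frac12W)$.
\end{lemma}
\begin{proof}
If $\la$ has at most $m$ rows, then
\[
 G_\la(t)=\det\Bigl(\oint e^{ts}s^{i-j-1}(1+s)^{-\la_i}\,ds\Bigr)_{1\le i,j\le m}.
\]
This is a form of Sch\"utz's formula \cite{Schutz}, and it can be checked as
follows. Differentiating row $i$ multiplies its integrand by $s=(1+s)-1$. The
resulting determinant vanishes if $i<m$ and $\la_i=\la_{i+1}$, or if $i=m$ and
$\la_m=0$. The remaining rows give \eqref{E:Gode}. The matrix is unitriangular
for $\la=\varnothing$, and otherwise its first row vanishes at $t=0$.

For $\la=\delta$, the row with $\la_i=k$ has integrand
$e^{ts}s^{m-j}(s(1+s))^{-k}$. Removing $c_k$ multiplies it by $1+s$. Now
substitute $s=u-\frac12$, perform column operations, and reverse the order of
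both the rows and the columns.
\end{proof}

In particular $W>0$ for $t>0$, and $W$ vanishes to order exactly $N$ at $t=0$.
For $t>0$ we define
\[
 h=\frac{W'}W,\qquad
 \rho_k=\frac{G_{\delta-c_k}}{G_\delta}-1=\frac{W_k}W-\frac12,\qquad
 Z=\sum_{k=1}^m\rho_k=\frac{G_\delta'}{G_\delta}=h-\frac m2 .
\]
The $\rho_k$ are positive, and $Z$ is nonincreasing by log-concavity. These
numbers have two interpretations. By \eqref{E:density},
\begin{equation}\label{E:endpoint}
 \PP(K=k\mid L=t)=\rho_k(t)/Z(t).
\end{equation}
Since $W_k/W$ is an odd function of $t$, Lemma~\ref{L:wronskian} and
\eqref{E:Gint}, evaluated at $-t$, give
\begin{equation}\label{E:tilt}
 \int e^{tS}\,d\mu_{\delta-c_k}\Big/\int e^{tS}\,d\mu_\delta=t\,\rho_k(t).
\end{equation}

\section{The wave function and the proof of Theorem~\ref{T:lpp}}\label{S:wave}

In this section a prime denotes differentiation in $t$. We set $E=u^2$ and
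\[
 \theta=\frac yu\,\partial_u=2y\,\partial_y,\qquad \DD=\theta-m,\qquad
 V=-2h'\ge0 .
\]

\subsection{A Lax pair}

Call a function $e^{tu}Q(u,t)$, with $Q$ polynomial in $u$, {\em admissible\/}
if $\oint e^{tu}Q\,y^{-k}du=0$ for $1\le k\le m$ and all $t>0$. Equivalently, its
odd part in $u$ vanishes to order at least $m$ at $u=\pm\frac12$. Admissibility
is preserved by $\partial_t$, by multiplication by $E$, and by $E\DD$. Since
$W\ne0$, an admissible function with $\deg Q<m$ is zero, and there is a unique
admissible function
\[
 \psi=e^{tu}P(u,t),\qquad P=u^m-h\,u^{m-1}+\cdots .
\]
It is the Wronskian of $F_1,\dots,F_m,e^{tu}$ divided by $W$. As $t\to\infty$,
the function $e^{-t/2}F_k$ equals a polynomial of degree $k-1$ up to an
exponentially small term. Hence
\begin{equation}\label{E:infty}
 P(u,t)\longrightarrow(u-\tfrac12)^m\qquad(t\to\infty),
\end{equation}
where the errors in the coefficients and their derivatives are exponentially
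small.

\begin{lemma}\label{L:lax}
Let $r=(th)'-t/4$. There is a function $q(t)$ such that
\begin{align}
 \psi''&=(E+V)\,\psi,\label{E:schr}\\
 E\,\DD\psi&=(tE+r)\,\psi'+q\,\psi.\label{E:lax}
\end{align}
\end{lemma}
\begin{proof}
The function $\psi''-E\psi=e^{tu}(2uP'+P'')$ is admissible. Its polynomial
factor has degree at most $m$, and the coefficient of $u^m$ is $V$. This proves
\eqref{E:schr}. Likewise
\[
 E\,\DD\psi-tE\psi'
 =e^{tu}\Bigl(-\tfrac t4\,uP+\bigl(u^3-\tfrac u4\bigr)\partial_uP-mu^2P-tu^2P'\Bigr)
\]
is admissible, of degree at most $m+1$, and the coefficient of $u^{m+1}$ is $r$.
After subtracting $r\psi'$ we are left with a multiple of $\psi$.
\end{proof}

Both equations are invariant under $u\mapsto-u$. They therefore hold for
$\psi_\pm=\psi(\pm u,t)$, and for
\[
 \Psi=\tfrac12(\psi_++\psi_-)=\sum_{j\ge0}b_j(t)\,y^j,\qquad
 \chi=\tfrac12(\psi_+-\psi_-).
\]
The functions $\Psi$ and $\chi/(uy^m)$ are entire in $y$.

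\begin{lemma}\label{L:diff}
For $1\le k<m$ we have
$\rho_k-\rho_{k+1}=(-1)^m\,(b_k'\,b_{m-k}-b_k\,b_{m-k}')$.
\end{lemma}
\begin{proof}
Let $\mathbf F=(F_k^{(j)})$ be the matrix defining $W$, and set
$X=\mathbf F'\mathbf F^{-1}$. Then $X_{kk}=W_k/W$ and
$X'=(\mathbf F''-X\mathbf F')\mathbf F^{-1}$. The column vector $F=(F_k)$
satisfies $F^{(j+1)}=XF^{(j)}$ for $j<m$. So all columns of
$\mathbf F''-X\mathbf F'$ vanish except the last, which is $F^{(m+1)}-XF^{(m)}$.
The same relations and the admissibility of $\psi$ show that the $k$th entry of
this column is
\[
 \oint u\,\psi\,y^{-k}\,du=\oint u\,\Psi\,y^{-k}\,du=b_{k-1}.
\]
Next, $\sum_{k=1}^mb_{m-k}\,y^{-k}$ differs from $\psi_-\,y^{-m}$ by an entire
function. For $0\le j<m$ this gives
\[
 \sum_{k=1}^m b_{m-k}F_k^{(j)}=\oint u^jP(-u,t)\,y^{-m}du
 =\begin{cases}(-1)^m&\text{if }j=m-1,\\0&\text{otherwise.}\end{cases}
\]
Thus the last row of $\mathbf F^{-1}$ has entries $(-1)^mb_{m-k}$, and
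$\rho_k'=(-1)^mb_{k-1}b_{m-k}$.

Equation \eqref{E:schr} says that $b_j''=(V+\frac14)b_j+b_{j-1}$. It follows that
the two sides of the asserted identity have the same derivative. Both tend to
zero as $t\to\infty$. Indeed $\rho_k\to0$, while for $j<m$ the coefficient $b_j$
can be read from the expansion of $\psi_-$ at $u=\frac12$, so $b_j$ and $b_j'$
decay by \eqref{E:infty}.
\end{proof}

\subsection{Estimates for the coefficients}

Define $g_0(t)$ and $g_1(t)$ by
\[
 (-2)^m\psi=g_0+g_1u+O(u^2).
\]
Both functions solve $g''=Vg$, so their squares are convex. By \eqref{E:infty}
we have $g_0\to1$ and $g_1-(t-2m)\to0$ as $t\to\infty$, exponentially fast and
together with derivatives. Therefore
\begin{equation}\label{E:g0}
 g_0\ge1,\qquad g_0'\le0,\qquad g_0g_1'-g_0'g_1=1 .
\end{equation}
Up to a constant, $g_1W$ is the Wronskian of the $m+1$ odd functions
$F_1,\dots,F_m,t$, and so it is $O(t^{N+m+1})$ as $t\to0$. Thus $g_1(0+)=0$. It
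follows that $g_1$ is positive and convex, with $0<g_1/t\le g_1'\le1$. The ratio
$\vartheta=g_1/g_1'$ satisfies $\vartheta'=1-V\vartheta^2$, whence
\begin{equation}\label{E:theta}
 0<\vartheta(t)\le t\qquad\text{and}\qquad
 \vartheta(t)\le\bigl(\inf_{s\le t}V(s)\bigr)^{-1/2}.
\end{equation}

The coefficients of $u^0$ and $u^1$ in \eqref{E:lax} give $rg_0'+qg_0=0$ and
$rg_1'+qg_1=-g_1/4$. Solving with the help of \eqref{E:g0}, we find
$r=-g_0g_1/4$ and $q=g_0'g_1/4$. Hence, for all $t>0$,
\begin{equation}\label{E:rq}
\begin{gathered}
 -\tfrac14\vartheta\le r\le0,\qquad -\tfrac14\le q\le0,\qquad
 r'+2q=-\tfrac14,\\
 r'+q=r/\vartheta,\qquad q'+rV=q/\vartheta .
\end{gathered}
\end{equation}
Since $th\to N$ as $t\to0$, the definition of $r$ gives
\begin{equation}\label{E:hV}
 th=N+\frac{t^2}8+\int_0^tr(s)\,ds,\qquad tV=2h-\frac t2-2r .
\end{equation}

Now set
\[
 d=1-\frac t{2m},\quad A=1-\frac{t^2}{4m^2}=d(2-d),\quad
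 \omega=\sqrt V,\quad \Lambda=t\omega,\quad \eps=\frac1{m\,d^{3/2}} .
\]
For the rest of this section, $t=t(m)$ satisfies the hypotheses of
Theorem~\ref{T:lpp}. That is, $t$ is bounded away from zero, $d>0$, and
$\eps\to0$.

\begin{lemma}\label{L:est}
We have $\Lambda^2=m^2A\,(1+O(\eps))$. The product $\omega\vartheta$ is bounded
above and below by positive constants, and
$g_1(t)\le2d^{-1/2}e^{-1/(2\eps)}$.
\end{lemma}
\begin{proof}
Write $d(s)=1-s/2m$. Since $h\ge m/2$ and $r\le0$, equation \eqref{E:hV} gives
$V(s)\ge m/s-\frac12\ge d(s)/2$ for $s<2m$. By \eqref{E:theta} and
\eqref{E:rq},
\begin{equation}\label{E:crude}
 4|r(s)|\le\vartheta(s)\le\sqrt{2/d(s)}\qquad(s<2m).
\end{equation}
Substituting this in \eqref{E:hV}, we obtain
$s^2V(s)=m^2-s^2/4+O(md^{-1/2})$ for $s\le t$. Thus
\[
 V(s)=\Bigl(\frac{m^2}{s^2}-\frac14\Bigr)(1+O(\eps))
 \qquad\text{uniformly for }0<s\le t .
\]
This proves the first assertion. Together with \eqref{E:theta}, it also gives
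$\omega\vartheta=O(1)$.

The interval $[t-1/\omega,t]$ has length $t/\Lambda=o(t)$. On it $m^2/s^2$
varies by $O(m^2/(t^2\Lambda))=O(\eps\omega^2)$, so $V\le2\omega^2$ there for
large $m$. The inequality $\vartheta'\ge1-2\omega^2\vartheta^2$ on this interval
bounds $\omega\vartheta(t)$ from below.

Finally, \eqref{E:crude} shows that $(\log g_1)'\ge\sqrt d/2$ on $[t,t+md]$, and
that $g_1\le\vartheta\le2/\sqrt d$ at the right endpoint. This gives the bound on
$g_1(t)$.
\end{proof}

We rescale the spectral variable by setting $z=E/V$ and $z_0=1/(4V)$. Then
\[
 y=V(z-z_0),\qquad \theta=2(z-z_0)\,\partial_z,\qquad (1+z_0)/\Lambda=O(\eps).
\]
For a solution $\phi$ of \eqref{E:schr} and \eqref{E:lax}, let $\vec\phi$ be the
column vector with entries $\phi$ and $\phi'/\omega$. Equation \eqref{E:lax} and
its $t$-derivative, simplified by \eqref{E:rq}, become
\begin{equation}\label{E:B}
 \DD\vec\phi=\Lambda B(z)\,\vec\phi,\qquad
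 B(z)=B_0(z)+\frac1\Lambda\,B_1+\frac{z_0}{\Lambda z}\,B_2,
\end{equation}
where
\[
 B_0=\begin{pmatrix}0&1\\z+1&0\end{pmatrix},\qquad
 B_1=\begin{pmatrix}0&0\\r/\omega&1\end{pmatrix},\qquad
 B_2=4\begin{pmatrix}q&r\omega\\q/(\omega\vartheta)&r/\vartheta\end{pmatrix}.
\]
By Lemma~\ref{L:est} and \eqref{E:rq}, we have $B_1=O(1+z_0)$ and $B_2=O(1)$. So
$B=B_0+O(\eps)$. Here and below, estimates for Laurent polynomials in $z$ refer
to their coefficients. The matrix $B_2$ has trace $-1$ and determinant $0$.

\begin{lemma}\label{L:mass}
We have $B(z_0)^2=(m/\Lambda)^2I$ and $2tZ=m^2d^2\,(1+O(\eps))$.
\end{lemma}
\begin{proof}
The matrix $\Lambda B(z_0)$ has trace zero. Evaluating \eqref{E:B} for
$\vec\Psi$ at $y=0$ shows that it multiplies the vector $(b_0,b_0'/\omega)$ by
$-m$. This vector is nonzero, because $b_0=e^{-t/2}P(-\frac12,t)$ is a nonzero
solution of $b_0''=(V+\frac14)b_0$. The first assertion follows. Taking the
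determinant, we get
\[
 m^2=16q^2+(t+4r)^2\bigl(V+\tfrac14\bigr)+4q'(t+4r)
 =t^2V+\frac{t^2}4+2tr+O(\Lambda),
\]
since $r=O(1/\omega)$, $q'=O(\omega)$, and $r^2=O(z_0)=O(\Lambda)$. By
\eqref{E:hV} this says that $2th=m^2+t^2/4+O(\Lambda)$. Hence
$2tZ=m^2d^2+O(m\sqrt d)$.
\end{proof}

\subsection{Moments}

The following proposition is the main step in the proofs of both theorems.

\begin{prop}\label{P:moments}
Let $p\ge1$ be a fixed odd integer, and set $x_k=2k-m$. Then
\[
 \frac1{\omega\Lambda^{p+2}}\sum_{k=1}^{m-1}x_k^p\,(m^2-x_k^2)\,(\rho_k-\rho_{k+1})
 \ \longrightarrow\ \frac2\pi\int_{-1}^1\eta^{p+1}\sqrt{1-\eta^2}\,d\eta .
\]
\end{prop}
\begin{proof}
We express the sum as a residue at $z_0$, and then evaluate the residues at
$\infty$ and at $0$. Implied constants may depend on $p$.

\smallskip\noindent{\em The sum as a residue.}
We have $B(z)-B(z_0)=(z-z_0)\,U$, where
$U=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)-B_2/(\Lambda z)$.
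By \eqref{E:B} and Lemma~\ref{L:mass},
\[
 (\DD^2-m^2)\,\vec\phi=\Lambda^2(z-z_0)\,C_0\,\vec\phi,\qquad
 C_0=UB+B(z_0)\,U+\frac2\Lambda\,\partial_zB=I+O(\eps).
\]
Define $C_{i+1}=C_iB+(2C_i+\theta C_i)/\Lambda$. Then
\begin{equation}\label{E:Cp}
 \DD^p(\DD^2-m^2)\,\vec\phi=\Lambda^{p+2}(z-z_0)\,C_p\,\vec\phi,\qquad
 C_p=B_0^p+O(\eps).
\end{equation}
The entries of $C_p$ are Laurent polynomials in $z$, with exponents bounded in
terms of $p$.

Let $\mathcal Q$ be the quadratic form $\mathcal Q(v)=\det(v,C_pv)$. Since
$\DD y^k=x_ky^k$, the coefficient of $y^m$ in
$\omega\det\bigl(\vec\Psi,\DD^p(\DD^2-m^2)\vec\Psi\bigr)$ is
\[
 \sum_{k=0}^mx_k^p\,(x_k^2-m^2)\,(b_k'\,b_{m-k}-b_k\,b_{m-k}').
\]
The terms $k=0$ and $k=m$ vanish. By Lemma~\ref{L:diff} and \eqref{E:Cp}, the
left side of the proposition equals
$-\Res_{z=z_0}\mathcal Q(\vec\Psi)/(-y)^m$.

Consider the symmetric matrix
\[
 R=\frac{\vec\Psi\,\vec\Psi^{\,T}-\vec\chi\,\vec\chi^{\,T}}{(-y)^m}
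  =\frac{\vec\psi_+\vec\psi_-^{\,T}+\vec\psi_-\vec\psi_+^{\,T}}{2\,(-y)^m}.
\]
The exponentials cancel, so $R$ is rational in $z$, and its only finite pole is
$z_0$. Hence
\[
 \mathcal R=\frac{\mathcal Q(\vec\Psi)-\mathcal Q(\vec\chi)}{(-y)^m}
 =(C_p)_{21}R_{11}+\bigl((C_p)_{22}-(C_p)_{11}\bigr)R_{12}-(C_p)_{12}R_{22}
\]
is rational, with finite poles only at $0$ and $z_0$. The function
$\mathcal Q(\vec\chi)/(-y)^m$ is regular at $z_0$, because $\vec\chi$ is
divisible by $y^m$. The function $\mathcal Q(\vec\Psi)$ is regular at $0$,
because the left side of \eqref{E:Cp} is entire for $\phi=\Psi$. Therefore
\begin{equation}\label{E:res}
 \Res_{z=z_0}\frac{\mathcal Q(\vec\Psi)}{(-y)^m}
 =[z^{-1}]\,\mathcal R+\Res_{z=0}\frac{\mathcal Q(\vec\chi)}{(-y)^m},
\end{equation}
where $[z^{-1}]$ refers to the expansion at infinity.

\smallskip\noindent{\em The expansion at infinity.}
We have $R_{11}=1+O(1/z)$. The expression $\psi_+\psi_-'-\psi_+'\psi_-$ does not
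depend on $t$, and it equals $-2u(-y)^m$ by \eqref{E:infty}. This identity and
\eqref{E:B} give
\[
 R_{12}^2-R_{11}R_{22}=z,\qquad \Lambda^{-1}\theta R=BR+RB^T .
\]
Call a linear operator on $\mathbb C[[z^{-1}]]$ {\em small\/} if it does not
raise the degree in $z$ and each of its matrix entries is $O(\eps)$. The operator
$\Lambda^{-1}\theta$ is small, and so is multiplication by any entry of $B-B_0$.
Solving the $(1,1)$ and $(1,2)$ entries of the differential equation, we find
small operators $\mathcal L_1$ and $\mathcal L_2$ with
\[
 R_{12}=\mathcal L_1R_{11},\qquad R_{22}=-(z+1)R_{11}+z\,\mathcal L_2R_{11}.
\]
The quadratic relation now reads
\[
 (1+z^{-1})R_{11}^2=1+R_{11}\,\mathcal L_2R_{11}-z^{-1}(\mathcal L_1R_{11})^2 .
\]
For $j\ge1$, the coefficient of $z^{-j}$ in this equation contains
$[z^{-j}]R_{11}$ linearly, with factor $2+O(\eps)$, and otherwise involves only
earlier coefficients of $R_{11}$. By induction, we have coefficientwise
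convergence
\[
 R_{11}\to(1+z^{-1})^{-1/2},\qquad R_{12}\to0,\qquad
 R_{22}\to-(z+1)(1+z^{-1})^{-1/2}.
\]
Write $p=2i+1$. Then $B_0^p=(z+1)^iB_0$, so
$\mathcal R\to2(z+1)^i\sqrt{z(z+1)}$ coefficientwise. Collapsing a large circle
onto the cut $[-1,0]$, we obtain
\[
 [z^{-1}]\,\mathcal R\ \longrightarrow\
 -\frac2\pi\int_{-1}^0(s+1)^i\sqrt{-s(s+1)}\,ds
 =-\frac2\pi\int_{-1}^1\eta^{p+1}\sqrt{1-\eta^2}\,d\eta .
\]

\smallskip\noindent{\em The residue at zero.}
Near $z=0$, write $\vec\chi=z^{1/2}(-y)^{m/2}\,v(z)$, where $z^{1/2}=u/\omega$
and $v=\sum_{j\ge0}v_jz^j$ is holomorphic. The vector $v_0$ is
$\pm(\omega g_1,\,g_1')$. By Lemma~\ref{L:est},
\[
 |v_0|=O(\omega g_1)=O\bigl((m/t)\,e^{-1/(2\eps)}\bigr).
\]
Equation \eqref{E:B} becomes
\[
 (z-z_0)(2z\,\partial_zv+v)=\bigl(z_0B_2+z(\Lambda B_0+B_1)\bigr)v .
\]
For fixed $j\ge1$, comparison of the coefficients of $z^j$ gives
\[
 \bigl|(2j+1+B_2)\,v_j\bigr|=O(\Lambda/z_0)\,\bigl(|v_{j-1}|+|v_{j-2}|\bigr),
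\]
where $v_{-1}=0$. The matrix $2j+1+B_2$ is bounded and has determinant
$2j(2j+1)$, so its inverse is bounded. Moreover
$\Lambda/z_0=4\Lambda^3/t^2=O((m/t)^2/\eps)$. We also have $m/t=O(1/\eps)$:
either $t\ge m$, or else $d\ge\frac12$ and $t$ is bounded away from zero. So each
fixed $v_j$ is bounded by a power of $1/\eps$ times $e^{-1/(2\eps)}$, and tends
to zero.

Since $\mathcal Q(\vec\chi)/(-y)^m=z\,\mathcal Q(v)$, the last term of
\eqref{E:res} is a quadratic form with bounded coefficients in a bounded number
of the $v_j$. It therefore tends to zero, which completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{T:lpp}}

We first condition on $L=t$, so that $K$ has the law \eqref{E:endpoint}. Set
$\xi=(2K-n)/m\in(-1,1)$. For even $l\ge0$ define
\[
 Q_l=\frac m2\,\EE\Bigl[\bigl(\xi+\tfrac1m\bigr)^{l+1}-\bigl(\xi-\tfrac1m\bigr)^{l+1}\Bigr]
 =\sum_{i\ge0}\binom{l+1}{2i+1}m^{-2i}\,\EE\,\xi^{l-2i}.
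\]
In particular $Q_0=1$. Summation by parts turns the sum in
Proposition~\ref{P:moments}, for $p=l+1$, into $2Zm^{l+2}(Q_l-Q_{l+2})$.
Lemmas~\ref{L:est} and \ref{L:mass} then give
\begin{equation}\label{E:Qrec}
 Q_l-Q_{l+2}=A^{l/2}\Bigl((2-d)^2\,\frac2\pi\int_{-1}^1\eta^{l+2}\sqrt{1-\eta^2}\,d\eta+o(1)\Bigr).
\end{equation}

In case (a) we have $d\to1-\gamma$ and $Q_l=(l+1)\,\EE\,\xi^l+o(1)$. So
\eqref{E:Qrec} determines the limits of all even moments of $\xi$. The odd
moments vanish by symmetry. Let $\varpi(x)$ be the expression in parentheses in
\eqref{E:sigma}. It vanishes at both ends of its interval of definition, and
\[
 \frac{d\varpi}{dx}=-\frac{x\sqrt{1-\gamma^2-x^2}}{1-x^2}.
\]
Integration by parts gives $\int\varpi\,dx=\pi(1-\gamma)^2/2$ and
\[
 \int\bigl((l+1)x^l-(l+3)x^{l+2}\bigr)\varpi\,dx
 =(1-\gamma^2)^{l/2+2}\int_{-1}^1\eta^{l+2}\sqrt{1-\eta^2}\,d\eta .
\]
Thus $\sigma_\gamma$ is a probability measure whose moments satisfy the limit of
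\eqref{E:Qrec}. This proves (a).

In case (b) we have $A\to0$ and $Am^{2/3}\to\infty$, and we need a crude tail
bound. By Harris' inequality,
\[
 G_{\delta-c_k}(t)-G_\delta(t)=\PP\bigl(L(\delta-c_k)\le t<L_k\bigr)
 \le G_{\delta-c_k}(t)\,\PP(L_k>t),
\]
so that $\rho_k\le(1+\rho_k)\,\PP(L_k>t)$. Rost's law of large numbers
\cite{Rost} and superadditivity give
\[
 \EE L_k\le\bigl(\sqrt k+\sqrt{n-k}\,\bigr)^2\le2n-\frac{(2k-n)^2}{2n}.
\]
If $|2k-n|\ge mA^{1/4}$ and $m$ is large, then $t-\EE L_k\ge m\sqrt A/4$. Write
the weights as squared moduli of standard complex Gaussian variables. Then
$\sqrt{L_k}$ is a $1$-Lipschitz function of these variables, and Gaussian
concentration yields
\[
 \PP(L_k>t)\le e^{-cmA}\le e^{-cm^{1/3}}
\]
for some constant $c>0$ and large $m$. Since $Z\ge m^{-1/3}$ for large $m$ by
Lemma~\ref{L:mass}, the conditional probability that $|\xi|\ge A^{1/4}$ decays
faster than any power of $m$. Hence $Q_{2l+2}=O(A^{(l+1)/2})$. Summing
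\eqref{E:Qrec} over the indices $l,l+2,\dots,2l$, we get
\[
 A^{-l/2}Q_l\ \longrightarrow\ \frac8\pi\int_{-1}^1\eta^{l+2}\sqrt{1-\eta^2}\,d\eta
 =(l+1)\,\frac8{3\pi}\int_{-1}^1\eta^l(1-\eta^2)^{3/2}\,d\eta .
\]
As $m\sqrt A\to\infty$, induction on $l$ shows that the moments of $\xi/\sqrt A$
converge to those of the density in (b). Finally
$m\sqrt A\sim\sqrt{n(2n-t)}$, which proves (b).

It remains to condition on $L\le t$. Since $Z=G_\delta'/G_\delta$ is
nonincreasing,
\[
 \PP(L\le t-\Delta\mid L\le t)\le e^{-\Delta Z(t)}.
\]
Both $tZ$ and $mdZ$ tend to infinity by Lemma~\ref{L:mass}. We may therefore
choose $\Delta=o(\min(t,md))$ with $\Delta Z\to\infty$. Every sequence of times
in $[t-\Delta,t]$ satisfies the hypotheses of the theorem, with the same limit
law and an asymptotically equal scale. Averaging over $L$ completes the proof.
\qed

\section{Networks of fixed length and the proof of Theorem~\ref{T:network}}
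\label{S:fixed}

By Lemma~\ref{L:rotate} we may take $j=M$. Part (c) is then contained in
Lemma~\ref{L:count}. Set $J=M-N$, $\mu=\mu_\delta$, and
$\mu_k=\mu_{\delta-c_k}$. Lemma~\ref{L:count} and \eqref{E:fint} give
\begin{equation}\label{E:two}
 \PP(\text{redundant})=\frac{mJ}M\,\frac{\int S^{J-1}d\mu}{\int S^Jd\mu},\qquad
 \PP(\text{essential},\ a_M=k)=\frac1M\,\frac{\int S^Jd\mu_k}{\int S^Jd\mu},
\end{equation}
where the first expression is read as zero if $J=0$. We compare the weight $S^J$
with the weight $e^{tS}$ of \eqref{E:tilt}.

\subsection{Choice of the parameter}

Let $s(t)$ be the mean of $S$ under the probability measure proportional to
$e^{tS}d\mu$. Its variance is $s'(t)$. Since $W(-t)=(-1)^NW(t)$, we have
$\int e^{tS}d\mu=t^{-N}e^{mt/2}W(t)$. By \eqref{E:hV},
\[
 s(t)=h+\frac m2-\frac Nt=\frac m2+\frac t8+\frac1t\int_0^tr .
\]
From $-t/4\le r\le0$ and $h'\le0$ we obtain, for all $t>0$,
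\begin{equation}\label{E:var}
 s(t)\ge\frac m2,\qquad s'(t)\le\min\Bigl(\frac14,\ \frac N{t^2}\Bigr).
\end{equation}
These bounds extend to $t=0$ by continuity.

Choose $t\ge0$ so that $t\,s(t)=J$, and write $s=s(t)$. For $t>0$ this condition
says that $M=t\,(m+Z(t))$. The right side is increasing in $t$. At $t=2\beta m$
with $0<\beta<1$ fixed, it is asymptotic to $(1+\beta)^2N$ by
Lemma~\ref{L:mass}. So if $\kappa<4$, then $t/2m\to\gamma$. If $\kappa\ge4$, then
$\liminf t/2m\ge1$, and $Z(t)/m\to0$ because $Z$ is nonincreasing. In both cases
\begin{equation}\label{E:mt}
 \frac{mt}M\ \longrightarrow\ \frac{4\gamma}{(1+\gamma)^2}.
\end{equation}

Let $\alpha_n$ be the law of $S-s$ under the probability measure proportional to
$e^{tS}d\mu$. Up to a constant factor, $S^Je^{-tS}$ equals $\varphi_n(S-s)$,
where
\[
 \varphi_n(x)=(1+x/s)^{ts}\,e^{-tx}.
\]
We have $0\le\varphi_n\le1$ for $x\ge-s$, and $\varphi_n(x)\ge e^{-tx^2/s}$ for
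$|x|\le s/2$. By \eqref{E:var}, the variance of $\alpha_n$ is at most $\frac14$,
and its product with $t/s$ is bounded. Chebyshev's inequality now shows that
$\int\varphi_n\,d\alpha_n$ is bounded below by a positive constant.

\subsection{Redundant comparators}

It follows that the mean of $S$ under the probability measure proportional to
$S^Jd\mu$ is $s+O(1)$. Applying Jensen's inequality to $1/S$ in \eqref{E:two}
gives
\[
 \PP(\text{redundant})\ge\frac{mJ}{M(s+O(1))}=\frac{mt}M\,\bigl(1+O(1/m)\bigr).
\]
By \eqref{E:mt},
\begin{equation}\label{E:red}
 \liminf\,\PP(\text{redundant})\ge\frac{4\gamma}{(1+\gamma)^2}.
\end{equation}
This proves the theorem when $\kappa\ge4$.

\subsection{Essential comparators}

Suppose that $\kappa<4$, and let $\phi\ge0$ be continuous on $[-1,1]$. We claim
that
\begin{equation}\label{E:ess}
 \liminf\,\EE\bigl[\phi(2a_M/n-1);\ \text{essential}\bigr]\ \ge\
 \ell:=\Bigl(\frac{1-\gamma}{1+\gamma}\Bigr)^2\int\phi\,d\sigma_\gamma .
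\end{equation}
Let $\nu_n$ be the image under $S\mapsto S-s$ of the measure
\[
 \frac{e^{tS}\sum_k\phi(2k/n-1)\,d\mu_k}{M\int e^{tS}d\mu}.
\]
By \eqref{E:two}, the expectation in \eqref{E:ess} is
$\int\varphi_n\,d\nu_n\big/\int\varphi_n\,d\alpha_n$.

Pass to a subsequence that attains the lower limit. The measures $\alpha_n$ are
tight and $t/s$ is bounded. We may thus assume that $\alpha_n\to\alpha$ weakly,
and that $\varphi_n$ converges locally uniformly to a positive continuous
function $\varphi$. By \eqref{E:var} we have
$\int e^{bx}d\alpha_n\le e^{b^2/8}$ for all $b\ge0$, so these integrals converge
to $\int e^{bx}d\alpha$. For fixed $b>0$, equation \eqref{E:tilt} gives
\[
 \int e^{bx}d\nu_n
 =\frac{t+b}M\sum_k\phi(2k/n-1)\,\rho_k(t+b)\cdot\int e^{bx}d\alpha_n
 \ \longrightarrow\ \ell\int e^{bx}d\alpha .
\]
Here we used Theorem~\ref{T:lpp}(a) and Lemma~\ref{L:mass} at time $t+b$. By the
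continuity theorem for Laplace transforms, $\nu_n\to\ell\alpha$ vaguely. Hence
$\liminf\int\varphi_n\,d\nu_n\ge\ell\int\varphi\,d\alpha$, while
$\int\varphi_n\,d\alpha_n\to\int\varphi\,d\alpha>0$. This proves \eqref{E:ess}.

For $\phi=1$, the lower bounds in \eqref{E:red} and \eqref{E:ess} add up to one.
Both are therefore limits, which is part (a). Applying \eqref{E:ess} to $\phi$
and to $\max\phi-\phi$ then gives part (b). This completes the proof of
Theorem~\ref{T:network}. \qed

\begin{thebibliography}{99}

\bibitem{AHR} O.~Angel, A.~E. Holroyd, and D.~Romik, \emph{The oriented swap
process}, Ann. Probab. \textbf{37} (2009), 1970--1998.

\bibitem{AHRV} O.~Angel, A.~E. Holroyd, D.~Romik, and B.~Vir\'ag, \emph{Random
sorting networks}, Adv. Math. \textbf{215} (2007), 839--868.

\bibitem{BGS} R.~Basu, S.~Ganguly, and A.~Sly, \emph{Delocalization of polymers
in lower tail large deviation}, Comm. Math. Phys. \textbf{370} (2019), 781--806.

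\bibitem{BKSTY} A.~S. Buch, A.~Kresch, M.~Shimozono, H.~Tamvakis, and A.~Yong,
\emph{Stable Grothendieck polynomials and $K$-theoretic factor sequences}, Math.
Ann. \textbf{340} (2008), 359--382.

\bibitem{CLS} C.~Ceballos, J.-P. Labb\'e, and C.~Stump, \emph{Subword complexes,
cluster complexes, and generalized multi-associahedra}, J. Algebraic Combin.
\textbf{39} (2014), 17--51.

\bibitem{Crum} M.~M. Crum, \emph{Associated Sturm--Liouville systems}, Quart. J.
Math. Oxford Ser. (2) \textbf{6} (1955), 121--127.

\bibitem{Dau} D.~Dauvergne, \emph{The Archimedean limit of random sorting
networks}, J. Amer. Math. Soc. \textbf{35} (2022), 1215--1267.

\bibitem{DZ} J.-D. Deuschel and O.~Zeitouni, \emph{On increasing subsequences of
i.i.d.\ samples}, Combin. Probab. Comput. \textbf{8} (1999), 247--263.

\bibitem{EG} P.~Edelman and C.~Greene, \emph{Balanced tableaux}, Adv. Math.
\textbf{63} (1987), 42--99.

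\bibitem{GHZ} S.~Ganguly, M.~Hegde, and L.~Zhang, \emph{Brownian bridge limit of
path measures in the upper tail of KPZ models}, preprint, 2023.

\bibitem{JM} M.~Jimbo and T.~Miwa, \emph{Monodromy preserving deformation of
linear ordinary differential equations with rational coefficients. II}, Phys. D
\textbf{2} (1981), 407--448.

\bibitem{Knuth} D.~E. Knuth, \emph{The art of computer programming, Vol.~3:
Sorting and searching}, second ed., Addison-Wesley, 1998.

\bibitem{KM} A.~Knutson and E.~Miller, \emph{Subword complexes in Coxeter
groups}, Adv. Math. \textbf{184} (2004), 161--176.

\bibitem{Liu} Z.~Liu, \emph{When the geodesic becomes rigid in the directed
landscape}, Electron. Commun. Probab. \textbf{27} (2022).

\bibitem{MQR} G.~Moreno~Flores, J.~Quastel, and D.~Remenik, \emph{Endpoint
distribution of directed polymers in $1+1$ dimensions}, Comm. Math. Phys.
\textbf{317} (2013), 363--380.

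\bibitem{Rost} H.~Rost, \emph{Non-equilibrium behaviour of a many particle
process: density profile and local equilibria}, Z. Wahrsch. Verw. Gebiete
\textbf{58} (1981), 41--53.

\bibitem{Schehr} G.~Schehr, \emph{Extremes of $N$ vicious walkers for large $N$:
application to the directed polymer and KPZ interfaces}, J. Stat. Phys.
\textbf{149} (2012), 385--410.

\bibitem{Schutz} G.~M. Sch\"utz, \emph{Exact solution of the master equation for
the asymmetric exclusion process}, J. Stat. Phys. \textbf{88} (1997), 427--445.

\end{thebibliography}

\end{document}
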